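\documentclass[a4paper,10pt,twoside,reqno]{amsart}

\usepackage[left=2cm,right=2cm,top=2cm,bottom=2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate,cite,hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\ee}{\varepsilon}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cF}{\mathcal{F}}
\renewcommand{\Im}{\operatorname{Im}}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
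\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[ ]{\textbf{Sobolev well-posedness of the Prandtl equations beyond flow reversal via regularity along the outer flow}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the two-dimensional Prandtl equations with monotonic initial data remain well-posed in Sobolev spaces after the flow has reversed, in a neighbourhood of any regular (for instance analytic) solution.\\
Our first result concerns a regular solution on $[0,T]$ which is monotonic at $t=0$ and may have any number of critical points afterwards. Every compatible perturbation of its datum that is small in a weighted Sobolev norm generates a solution on the whole of $[0,T]$, with Lipschitz dependence on the datum.\\
Secondly, for every positive analytic outer flow with an adverse pressure gradient at some point, we obtain an open set of monotonic Sobolev data whose solutions develop back flow and continue to exist.\\
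The proofs measure regularity in time along the outer flow. In this direction the monotonic stage gains more than the instability of G\'erard-Varet and Dormy can take away.
\end{abstract}

\maketitle

\section{Introduction}

\noindent
This paper asks whether the high-frequency instability of non-monotonic boundary layers affects a flow that starts monotonic and reverses only later. We work with the nonlinear Prandtl system
\begin{equation}\label{eq:Prandtl}
\begin{cases}
\partial_t u+u\,\partial_x u+v\,\partial_y u-\partial_y^2u=-\partial_x p,\qquad &(t,x,y)\in(0,T)\times\T\times\R_+,\\
\partial_xu+\partial_yv=0,&(t,x,y)\in(0,T)\times\T\times\R_+,\\
u_{|y=0}=v_{|y=0}=0,\qquad \lim\limits_{y\to\infty}u=U,\qquad u_{|t=0}=u_0 .
\end{cases}
\end{equation}
Throughout, the outer flow $U=U(t,x)$ is positive and real-analytic on $I\times\T$, where $I$ is an open interval containing $[0,T]$, and $-\partial_xp=\partial_tU+U\partial_xU$.

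\smallskip\noindent
Our first result (cf.~Theorem~\ref{thm:main}) states that, near any regular solution, data of finite regularity generate solutions that survive the loss of monotonicity. Our second result (cf.~Corollary~\ref{cor:reversal}) states that this situation occurs under every adverse pressure gradient.

\smallskip\noindent
The results are stated in Sections~\ref{sec:intro-main} and~\ref{sec:intro-reversal}, and the mechanism is outlined in Section~\ref{sec:intro-idea}. In Section~\ref{sec:forms} we rewrite \eqref{eq:Prandtl} as a local system, whose linearisation is solved in Section~\ref{sec:linear}. Sections~\ref{sec:proof-main} and~\ref{sec:proof-cor} contain the proofs of the two results, and Section~\ref{sec:example} gives an explicit example.

\subsection{Well-posedness after the loss of monotonicity}\label{sec:intro-main}$\,$

\smallskip\noindent
The theory of \eqref{eq:Prandtl} is organised by the sign of $\partial_yu$. When $\partial_yu>0$, the system is locally well-posed in spaces of finite regularity \cite{OS,AWXY,MW}. There are global weak solutions for favourable pressure \cite{XZ}, and global classical solutions for constant $U$ \cite{JLY}. Zhu and Wang \cite{ZW} have recently allowed a degenerate critical point in an increasing datum; their solutions become strictly monotonic at once. Under an adverse pressure gradient, however, the wall shear can vanish in finite time \cite{WZ}, and this is where these theories stop.

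\smallskip\noindent
A reversed profile has an interior minimum. At a non-degenerate extremum the linearised equations have modes that grow like $e^{c\sqrt{|k|}\,t}$ in the tangential frequency $k$ \cite{CHT,GVD}. De Anna and Kortum \cite{DK1} computed these modes explicitly by means of the harmonic oscillator. They cause linear ill-posedness in Sobolev spaces \cite{GVD,GVN} and even in the Gevrey class $4$ \cite{DK2}, and they obstruct Lipschitz dependence in the nonlinear problem \cite{GuoN}. Accordingly, the existence theories for non-monotonic flows require data that are analytic or Gevrey of order at most $2$ in $x$ \cite{SC,LCS,KV,GVM,LY,DGV}, at least near the critical points \cite{KMVW}.

\smallskip\noindent
In all these ill-posedness results the perturbation is inserted when the flow is already non-monotonic. It is pointed out in \cite{DK2} that a non-autonomous equation may be well-posed from a fixed initial time although its propagator between later times is unbounded. That paper rules this out for a class of shear flows which are non-monotonic from the start. We prove that well-posedness from the initial time does hold, for the nonlinear equations, when the flow starts monotonic.

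\smallskip\noindent
Let $X$ be the flow of $U$, so that $\partial_tX=U(t,X)$ and $X(0,\xi)=\xi$, and let $J=\partial_\xi X>0$. We describe a solution by its \emph{profile} $W$:
\begin{equation}\label{eq:profile}
u(t,x,y)=U(t,x)-J(t,\xi)\,e^{-z}\,W(t,\xi,z),\qquad x=X(t,\xi),\quad z=J(t,\xi)\,y .
\end{equation}
We write $C^k_b$ for the functions on $[0,T]\times\T\times[0,\infty)$ with bounded continuous derivatives up to order $k$. We write $\cG$ for those which satisfy $|\partial^\alpha F|\le C^{|\alpha|+1}(\alpha!)^{3/2}$ for some $C$ and all $\alpha$. A solution is \emph{regular} if its profile lies in $\cG$. This holds after the initial time for every solution such that $W$ and $\partial_zW$ are bounded and holomorphic in a strip $|\Im\xi|<r$ (cf.~Proposition~\ref{prop:analytic}). Perturbations of the datum are measured by
\[
\|f\|_s:=\big\|(1+y)e^{y}f\big\|_{H^s(\T\times\R_+)} .
\]
A datum is \emph{compatible to order $j$} if $u,\partial_tu,\dots,\partial_t^ju$, computed at $t=0$ from the equations, vanish at $y=0$.

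\begin{theorem}\label{thm:main}
Let $\bar u$ be a regular solution of \eqref{eq:Prandtl} on $[0,T]$ whose initial datum $\bar u_0$ satisfies
\begin{equation}\label{eq:monotone}
\inf_{\T\times\R_+}e^{y}\,\partial_y\bar u_0>0 .
\end{equation}
Let $k\ge2$ be an integer, $L=9k+27$ and $s=19k+62$. There exist $\delta,C>0$ such that the following holds for all data $u_0$ that are compatible to order $L+1$ and satisfy $\|u_0-\bar u_0\|_s\le\delta$.
\begin{enumerate}[(i)]
\item System \eqref{eq:Prandtl} has a classical solution $u$ on the whole interval $[0,T]$, with profile $W\in C^k_b$. For $u_0=\bar u_0$ this solution is $\bar u$.
\item The profiles generated by two such data satisfy $\|W-W'\|_{C^k_b}\le C\,\|u_0-u_0'\|_s$.
\item $u$ is the only solution with datum $u_0$ that is admissible in the sense of Definition~\ref{def:admissible}.
\end{enumerate}
\end{theorem}

\noindent
No assumption is made on the shape of $\bar u$ for $t>0$. It may reverse and have any number of critical points, degenerate or not. Neither $T$ nor $\bar u$ is small. The perturbation has only finitely many derivatives in $x$ and $y$, also in the region where the critical points will appear. For instance, any small $H^s$ function supported in a fixed compact subset of $\T\times(0,\infty)$ is allowed. To our knowledge, this is the first existence and stability theorem for open sets of Sobolev data that covers times at which $\partial_yu$ changes sign.

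\begin{remark}\label{rmk:limits}
The theorem has the following limits. It concerns a neighbourhood of a regular solution, and does not claim that every monotonic solution reaches its reversal time without forming a singularity. The outer flow is analytic and is approached exponentially. Uniqueness holds in a class of solutions that are Gevrey in time, in coordinates attached to $\bar u$. This class involves no smallness, but we do not prove uniqueness among all Sobolev solutions. We have not tried to optimise $s$.
\end{remark}

\subsection{Reversal under an adverse pressure gradient}\label{sec:intro-reversal}$\,$

\smallskip\noindent
The next statement shows that Theorem~\ref{thm:main} always reaches beyond the monotonic regime when the outer flow decelerates somewhere. It applies, for instance, to every non-constant steady outer flow.

\begin{cor}\label{cor:reversal}
Assume that $\partial_xp(0,x_0)>0$ for some $x_0\in\T$, and let $k,L,s$ be as above. There exist $T,\delta>0$ and a compatible datum $\bar u_0$ with the following property. Every $u_0$ that is compatible to order $L+1$ and satisfies $\|u_0-\bar u_0\|_s\le\delta$ is strictly increasing in $y$, and it generates a solution on $[0,T]$ which satisfies (i)--(iii) and
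\[
\partial_yu(T,x_0,0)<0 .
\]
\end{cor}

\subsection{Damping and growth along the outer flow}\label{sec:intro-idea}$\,$

\smallskip\noindent
Monotonic solutions gain Gevrey regularity in $x$, as shown by Li, Wu and Xu \cite{LWX}. The order obtained there is larger than $3$, which is too weak to compensate $e^{c\sqrt{|k|}t}$. The obstacle is that the shear, and with it the smoothing in $x$, disappears as $y\to\infty$.

\smallskip\noindent
We therefore measure regularity in a different direction. Heuristically, an observer who moves with the outer flow sees a wave of frequency $k$ at height $y$ oscillate in time with frequency $\tau\approx k(U-u)$. A monotonic layer damps this wave at the rate $|\tau|^{2/3}$, uniformly in $y$. After reversal the wave grows at most at the rate $|\tau|^{1/2}$, because the inequality $u<U$ persists and allows us to trade derivatives in $x$ for derivatives in $t$. Since $2/3>1/2$, an arbitrarily short monotonic stage outweighs an arbitrarily long unstable one. The waves that escape the damping travel with the speed of the outer flow, and they are not amplified either.

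\smallskip\noindent
To make this rigorous we introduce a normal coordinate which is transported and diffused by the flow. It coincides with Crocco's variable for small times, but remains a coordinate after reversal. It can be seen as a nonlinear counterpart of the auxiliary unknown of Dietert and G\'erard-Varet \cite{DGV}. The rescaling $z=Jy$ goes back to Kukavica and Vicol \cite{KV}. The use of subellipticity for monotonic Prandtl flows is due to \cite{LWX}, and our Lemma~\ref{lem:subelliptic} adapts the classical commutator argument for kinetic equations (cf.~\cite{Bouchut}). The nonlinear problem is solved by Newton's method with a loss of radius, as in \cite{Nirenberg}.

\section{Equivalent forms of the Prandtl system}\label{sec:forms}

\noindent
We perform two changes of variables, which are summarised in Table~\ref{tab:variables}. From now on, subscripts $t,\xi,z,\zeta$ denote partial derivatives.

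\begin{table}[h]
\centering
\renewcommand{\arraystretch}{1.5}
\begin{tabular}{|c|c|c|}
\hline
\multicolumn{3}{|c|}{\textbf{Variables}}\\ \hline
$(x,y)$ & $(\xi,z)$ with $x=X(t,\xi)$, $z=Jy$ & $(\xi,\zeta)$ with $z=Z(t,\xi,\zeta)$\\ \hline
\multicolumn{3}{|c|}{\textbf{Unknowns}}\\ \hline
$u$ & $w=(U-u)/J=e^{-z}W$ & $m=e^{\zeta}w$,\quad $Q=\zeta_z^2$\\ \hline
\multicolumn{3}{|c|}{\textbf{Conditions at the wall}}\\ \hline
$u=v=0$ & $w=h$,\quad $V=0$ & $m=h$,\quad $Q_\zeta-2Q+2G/\nu=0$\\ \hline
\end{tabular}
\caption{The three formulations of the problem}
\label{tab:variables}
\end{table}

\subsection{Following the outer flow}$\,$

\noindent
We introduce the analytic functions of $(t,\xi)$
\[
\nu=J^2,\qquad h=U(t,X)/J>0,\qquad c_1=2J_t/J,\qquad c_2=-J_\xi/J .
\]
The map $(x,y)\mapsto(\xi,z)$ preserves area, and a fluid particle has $\dot\xi=-w$. We differentiate $u=X_t-Jw$ along its path and use $X_{tt}=-\partial_xp$. This shows that \eqref{eq:Prandtl} is equivalent to
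\begin{equation}\label{eq:w}
\cP w+c_1w+c_2w^2=0,\qquad \cP:=\partial_t-w\partial_\xi+V\partial_z-\nu\partial_z^2,\qquad V=\int_0^zw_\xi\,dz',
\end{equation}
with $w_{|z=0}=h$ and $w\to0$ at infinity. Here $V=\dot z=Jv+(J_t-wJ_\xi)y$. The profile satisfies
\begin{equation}\label{eq:W}
W_t-\nu W_{zz}=wW_\xi-(V+2\nu)W_z+(V+\nu-c_1-c_2w)W .
\end{equation}
Let $\bar u$ be as in Theorem~\ref{thm:main}. Integrating \eqref{eq:monotone} from infinity gives $\inf\bar W_{|t=0}>0$. We regard \eqref{eq:W} as a linear equation with bounded coefficients, and the maximum principle yields
\begin{equation}\label{eq:positive}
\inf_{[0,T]\times\T\times\R_+}\bar W>0 .
\end{equation}

\subsection{A further reduction through a change of the normal variable}$\,$

\noindent
Let $G=G(t,\xi,\zeta)$ be a given function. We look for a coordinate $\zeta(t,\xi,z)$, with inverse $Z(t,\xi,\zeta)$, such that
\begin{equation}\label{eq:gauge}
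\cP\zeta=G(t,\xi,\zeta)-\nu\zeta_z^2,\qquad \zeta_{|z=0}=0,\qquad\zeta_z>0 .
\end{equation}
We regard $m=e^\zeta w$ and $Q=\zeta_z^2$ as functions of $(t,\xi,\zeta)$.

\begin{lemma}\label{lem:equivalence}
If $w$ and $\zeta$ are smooth solutions of \eqref{eq:w} and \eqref{eq:gauge}, then $\Phi=(m,Q)$ solves $\cF(\Phi)=0$, where
\begin{equation}\label{eq:system}
\begin{aligned}
\cF_1&=m_t-e^{-\zeta}m\,m_\xi-\nu Q(m_{\zeta\zeta}-m_\zeta)+G(m_\zeta-m)+c_1m+c_2e^{-\zeta}m^2,\\
\cF_2&=Q_t-e^{-\zeta}m\,Q_\xi-\nu Q(Q_{\zeta\zeta}-Q_\zeta)+\tfrac\nu2Q_\zeta^2+GQ_\zeta-2G_\zeta Q+2e^{-\zeta}Q\,m_\xi,
\end{aligned}
\end{equation}
with the boundary conditions
\begin{equation}\label{eq:bc}
m=h,\qquad Q_\zeta-2Q+2G/\nu=0\qquad\text{at }\zeta=0 .
\end{equation}
Conversely, let $(m,Q)$ be a bounded classical solution of \eqref{eq:system}--\eqref{eq:bc} with $\inf Q>0$. Then $Z=\int_0^\zeta Q^{-1/2}d\zeta'$ and $w=e^{-\zeta}m$ define a classical solution of \eqref{eq:w}.
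\end{lemma}

\begin{proof}
Set $\Theta=(\partial_t-w\partial_\xi+V\partial_z)\zeta$, or equivalently
\begin{equation}\label{eq:V}
V=Z_t-wZ_\xi+\Theta Z_\zeta .
\end{equation}
Since $\zeta_{zz}=Q_\zeta/2$, the equation in \eqref{eq:gauge} means that
\begin{equation}\label{eq:Theta}
\Theta=G-\nu Q+\tfrac\nu2Q_\zeta .
\end{equation}
In the new variables we then have $\cP=\partial_t-w\partial_\xi+G\partial_\zeta-\nu Q(\partial_\zeta^2+\partial_\zeta)$. Hence the first equation in \eqref{eq:w} is $e^{-\zeta}\cF_1=0$. By \eqref{eq:V}, the condition $V_{|z=0}=0$ is equivalent to $\Theta_{|\zeta=0}=0$, which is the second condition in \eqref{eq:bc}. Differentiating \eqref{eq:V} in $\zeta$, we see that the relation $V_z=w_\xi$ in the old variables is equivalent to
\[
\partial_tZ_\zeta-\partial_\xi(wZ_\zeta)+\partial_\zeta(\Theta Z_\zeta)=0
\]
in the new ones. With $Z_\zeta=Q^{-1/2}$ this reads $Q_t-wQ_\xi+\Theta Q_\zeta-2Q(\Theta_\zeta-w_\xi)=0$, which is $\cF_2=0$ by \eqref{eq:Theta}. For the converse we define $\Theta$ by \eqref{eq:Theta} and $V$ by \eqref{eq:V}, and read the same equivalences backwards.
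\end{proof}

\noindent
We now choose $G$. By \eqref{eq:monotone} there is $t_0\le\min(1,T/2)$ such that $\bar W-\bar W_z$ has a positive lower bound for $t\le2t_0$. Let $\chi_0(t)\in[0,1]$ be a Gevrey-$3/2$ function equal to $1$ for $t\le t_0$ and to $0$ for $t\ge2t_0$. We set
\[
\bar\zeta=z-\chi_0(t)\log(\bar W/h),\qquad\text{so that}\qquad \bar\zeta_z=1-\chi_0+\chi_0\,\frac{\bar W-\bar W_z}{\bar W}\ge c>0 .
\]
We \emph{define} $G$ by requiring that $(\bar w,\bar\zeta)$ satisfies \eqref{eq:gauge}. The function $G$ is then kept fixed for all the perturbed solutions. The Gevrey class is stable under products, composition and inversion \cite{Komatsu}. Together with \eqref{eq:positive}, this gives
\[
G,\ \bar Z-\zeta,\ \bar m,\ \bar Q\in\cG,\qquad \inf\bar m>0,\qquad\inf\bar Q>0 .
\]
For $t\le t_0$ we have $\bar\zeta=-\log(\bar w/h)$, which is a logarithmic Crocco variable. Therefore
\begin{equation}\label{eq:Crocco}
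\bar m=h,\qquad G=c_1+h_t/h+e^{-\zeta}(c_2h-h_\xi),\qquad \cF_1(h,Q)=0\ \text{ for every }Q\qquad(t\le t_0).
\end{equation}

\subsection{The equation for the perturbation}$\,$

\noindent
Let $\varpi(\zeta)=(1+4\zeta)/(1+\zeta)^2$. This weight is comparable to $(1+\zeta)^{-1}$ and satisfies $\varpi(0)=1$, $\varpi'(0)=2$. We write
\[
\Phi=\bar\Phi+\varpi\Psi,\qquad\Psi=(f,g).
\]
Then \eqref{eq:bc} becomes $f=0$ and $g_\zeta=0$ at $\zeta=0$. Let $\cH=L^2(\T\times\R_+)$, with norm $\|\cdot\|$, and
\[
\cV=\{\varphi:\ \varphi,\varphi_\zeta\in\cH\},\qquad \cD=\{\varphi:\ \varphi,\varphi_\zeta,\varphi_{\zeta\zeta},e^{-\zeta}\varphi_\xi\in\cH\}.
\]
We denote by $\cD_1$ and $\cD_2$ the subspaces of $\cD$ with Dirichlet and Neumann condition at $\zeta=0$. For pairs, $\cD$ stands for $\cD_1\times\cD_2$. The spaces $\cH^n$ and $\cD^n$ consist of the functions whose $\xi$-derivatives up to order $n$ lie in $\cH$ and $\cD$.

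\smallskip\noindent
Since $\cF$ is a polynomial of degree two, the problem takes the form
\begin{equation}\label{eq:N}
\cN(\Psi):=\varpi^{-1}\cF(\bar\Phi+\varpi\Psi)=\partial_t\Psi+\mathcal A\Psi+\cQ(\Psi,\Psi)=0,
\end{equation}
where $\mathcal A$ is linear, $\cQ$ is symmetric and bilinear, and all coefficients lie in $\cG$. Each term of $\cQ(\Psi,\Psi)$ multiplies a component of $\Psi$ or $\Psi_\zeta$ by a component of $\Psi$, $\Psi_\zeta$, $\Psi_{\zeta\zeta}$ or $e^{-\zeta}\Psi_\xi$. The Sobolev inequalities in $\xi$ and in $\zeta$ thus give
\begin{equation}\label{eq:Q}
\|\cQ(\Psi,\Psi')\|\le C\|\Psi\|_{\cD^1}\|\Psi'\|_{\cD},\qquad
\|\cQ(\Psi,\Psi')\|_{\cH^n}\le C\|\Psi\|_{\cD^n}\|\Psi'\|_{\cD^n}\quad(n\ge2).
\end{equation}
Moreover, the first component of $\cQ(\Psi,\Psi')$ vanishes when those of $\Psi$ and $\Psi'$ do.

\begin{definition}\label{def:admissible}
A solution of \eqref{eq:Prandtl} is \emph{admissible} if it arises through Lemma~\ref{lem:equivalence} from a solution $\Psi\in C^1([0,T];\cD^2)$ of \eqref{eq:N} such that $\inf m>0$, $\inf Q>0$, $m=h$ for $t\le t_0$, and $t\mapsto\Psi(t)\in\cD^2$ is of Gevrey class $3/2$ on $[\tau,T]$ for every $\tau>0$.
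\end{definition}

\noindent
The linearisation $\cL_\Psi=\partial_t+\mathcal A+2\cQ(\Psi,\cdot)$ of $\cN$ at $\Psi$ acts on a pair $\Xi=(f,g)$ by
\begin{equation}\label{eq:L}
\cL_\Psi\Xi=\big(f_t+A_1f-b\,g,\ \ g_t+A_2g-Bf\big),\qquad b=\nu(m_{\zeta\zeta}-m_\zeta),\qquad Bf=e^{-\zeta}(Q_\xi f-2Qf_\xi).
\end{equation}
Here $(m,Q)=\bar\Phi+\varpi\Psi$, and both $A_1$ and $A_2$ have the form
\begin{equation}\label{eq:A}
A=-e^{-\zeta}m\,\partial_\xi-a\,\partial_\zeta^2+a_1\partial_\zeta+a_0,\qquad a=\nu Q .
\end{equation}
The coefficient $a_1$ is affine in $(\Psi,\Psi_\zeta)$, and $a_0$ is affine in $(\Psi,\Psi_\zeta,\Psi_{\zeta\zeta},\Psi_\xi)$. If $\Psi\in\cD^2$, then $m,m_\xi,a,a_\zeta,a_1$ are bounded, while $a_0$ and $b$ lie in $L^\infty+L^\infty_\xi L^2_\zeta$. We denote the norm of this space by $\|\cdot\|_*$ and note that
\begin{equation}\label{eq:multiplier}
\|b\varphi\|\le C\|b\|_*\,\|\varphi\|^{1/2}\|\varphi\|_\cV^{1/2}.
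\end{equation}
The Prandtl instability is contained in the coupling through $b$ and $B$. This coupling is triangular as long as $m=h$, because then $b=0$.

\section{The linearised system}\label{sec:linear}

\noindent
In this section $n\ge2$ is fixed, $\varkappa=3n+3$ and $L=3\varkappa$. For $K\ge1$ and $\theta>0$ we use the Gevrey radius
\[
\rho(t)=\theta\,t^2e^{-Kt},
\]
which first grows from zero and then decays. For a Banach space $E$ and $l\ge0$ we set
\[
\|\Xi\|_{\theta,l,E}=\sum_{N\ge0}\frac{\|t^{-l}\rho^N\partial_t^N\Xi\|_{L^2(0,T;E)}}{N!^{3/2}},\qquad
|\Psi|_\theta=\sum_{j\ge0}\frac{j+1}{j!^{3/2}}\,\sup_{0<t\le T}\rho^{(j-1)_+}\|\partial_t^j\Psi\|_{\cD^n}.
\]
We define $[\Xi]_{\theta,l,E}$ like $\|\Xi\|_{\theta,l,E}$, with $L^\infty$ in place of $L^2$. We always take $\theta$ so small that $\rho\le1$ and that the coefficients of $\cN$ have bounded norms $|\cdot|_\theta$ (with $C^{n+2}_b$ in place of $\cD^n$), uniformly in $K$ and $\theta$. Leibniz' rule and \eqref{eq:Q} then give
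\begin{equation}\label{eq:product}
\|\cQ(\Xi,\Xi')\|_{\theta,l+l',\cH^n}\le C\,[\Xi]_{\theta,l,\cD^n}\,\|\Xi'\|_{\theta,l',\cD^n}.
\end{equation}
We apply the Sobolev inequality on $(0,T)$ to $t^{2-l}\rho^N\partial_t^N\Xi$, and we absorb powers of $N$ by lowering $\theta$. For $\theta'<\theta$ and $4\le l\le L$ we obtain
\begin{equation}\label{eq:Sobolev}
[\Xi]_{\theta',l-2,\cD^n}+|\Xi|_{\theta'}\le C(\theta-\theta')^{-3}\,\|\Xi\|_{\theta,l,\cD^n},
\end{equation}
where $C$ depends on $K$ and on a lower bound for $\theta'$. We shall linearise at states $\Psi$ such that
\begin{equation}\label{eq:H}
|\Psi|_\theta\le M,\qquad m\ge1/M,\qquad Q\ge1/M,\qquad m=h\ \text{ for }t\le t_0 .
\end{equation}

\begin{prop}\label{prop:linear}
For every $M$ there exist $K_0$ and $\theta_0$ with the following property. Let $K\ge K_0$, $0<\theta'<\theta\le\theta_0$ and $\varkappa<l\le L$, and let $\Psi$ satisfy \eqref{eq:H}. Let $F=(F_1,F_2)$ satisfy $\|F\|_{\theta,l,\cH^n}<\infty$ and $F_1=0$ for $t\le t_0$. Then the equation $\cL_\Psi\Xi=F$ has a solution whose first component vanishes for $t\le t_0$, and
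\begin{equation}\label{eq:linear}
\|\Xi\|_{\theta',l-\varkappa,\cD^n}\le C(\theta-\theta')^{-n-1}\,\|F\|_{\theta,l,\cH^n}.
\end{equation}
The constant depends on $M$, $K$ and a lower bound for $\theta'$. The solution is unique among the $\cD$-valued functions that are of Gevrey class $3/2$ on every $[\tau,T]$, $\tau>0$, and satisfy $\liminf_{t\to0}\|\Xi(t)\|=0$.
\end{prop}

\noindent
The proposition rests on an estimate for a single equation, in which we keep track of a further parameter $\gamma\ge1$. For $1\le l\le L$ we set
\[
\omega_N(t)=t^{-l}e^{-Kt-\gamma(t-t_0)_+}\frac{\rho^N}{N!^{3/2}},\qquad
\Lambda_N(t)=(N+1)\Big(K+\frac1t\Big)+\gamma\mathbf 1_{t>t_0},
\]
and we write $\varphi_N=\omega_N\partial_t^N\varphi$ for any function $\varphi$. With $E_N(\varphi)^2=\int_0^T\big(\Lambda_N\|\varphi_N\|^2+\|\partial_\zeta\varphi_N\|^2\big)dt$, we define
\[
\cE_q(\varphi)=\sum_N(N+1)^qE_N(\varphi),\qquad
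\cR_q(F)=\sum_N(N+1)^q\big\|\Lambda_N^{-1/2}F_N\big\|_{L^2\cH},\qquad
\cS_q(\varphi)=\sum_N(N+1)^q\big\|\rho\Lambda_N^{-1/2}\varphi_N\big\|_{L^2\cD}.
\]

\begin{prop}\label{prop:scalar}
For every $M$ there exist $K_0,\theta_0$ and $C$ such that the following holds for all $K\ge K_0$, $\theta\le\theta_0$, $\gamma\ge1$ and $q\in\{0,1/2\}$. Assume \eqref{eq:H}, and let $P=\partial_t+A_i$ with $i\in\{1,2\}$. If $\cR_q(F)<\infty$, then $P\varphi=F$ has a unique solution $\varphi\in C^\infty((0,T];\cD_i)$ with $\liminf_{t\to0}\|\varphi(t)\|=0$, and
\begin{equation}\label{eq:scalar}
\cE_q(\varphi)+\cS_{q-1/2}(\varphi)\le C\,\cR_q(F).
\end{equation}
If $F$ vanishes for $t\le t_0$, then so does $\varphi$.
\end{prop}

\begin{proof}[Proof of Proposition~\ref{prop:linear}]
We first solve the system without $\xi$-derivatives, for any $1\le l\le L$. By \eqref{eq:H},
\[
\sum_{j\ge0}\frac1{j!^{3/2}}\sup_t\rho^j\big(\|\partial_t^jb\|_*+\|\partial_t^jB\|_{\cD\to\cH}\big)\le C,
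\]
and $b=0$ for $t\le t_0$. We have $\Lambda_N\ge N+1$ everywhere and $\Lambda_N\ge\gamma$ for $t>t_0$. Hence Leibniz' rule and \eqref{eq:multiplier} give
\begin{equation}\label{eq:coupling1}
\cR_{1/2}(bg)\le C\sum_N\|g_N\|_{L^2(t_0,T;\cH)}^{1/2}\,\|g_N\|_{L^2\cV}^{1/2}\le C\gamma^{-1/4}\,\cE_0(g).
\end{equation}
Let $\rho_*=\min_{[t_0,T]}\rho$. If $f$ vanishes for $t\le t_0$, then, since $\Lambda_N$ increases with $N$,
\begin{equation}\label{eq:coupling2}
\cR_0(Bf)\le C\rho_*^{-1}\,\cS_0(f).
\end{equation}
Given $g$, we solve $f_t+A_1f=bg+F_1$ by Proposition~\ref{prop:scalar} with $q=1/2$. We then solve $\tilde g_t+A_2\tilde g=Bf+F_2$ with $q=0$. By \eqref{eq:coupling1} and \eqref{eq:coupling2}, the map $g\mapsto\tilde g$ has Lipschitz constant at most $C\rho_*^{-1}\gamma^{-1/4}$ for the norm $\cE_0$. We fix $\gamma$ so that this is at most $1/2$. The fixed point yields a solution $\Xi=(f,g)$ with
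\[
\cS_0(f)+\cS_{-1/2}(g)\le C\big(\cR_{1/2}(F_1)+\cR_0(F_2)\big)\le C\|F\|_{\theta,l,\cH}.
\]
From now on the constants may depend on $K$, $\gamma$ and a lower bound for $\theta'$. Since $\rho\Lambda_N^{-1/2}\ge c\,t^3(N+1)^{-1/2}$, we obtain for $l\ge3$
\begin{equation}\label{eq:linear0}
\|\Xi\|_{\theta',l-3,\cD}\le C(\theta-\theta')^{-1}\|F\|_{\theta,l,\cH}.
\end{equation}

\smallskip\noindent
For uniqueness, let $F=0$. On $(0,t_0]$ the system is triangular, so the energy inequality of Lemma~\ref{lem:stationary}(i) gives $f=0$ and then $g=0$ there. Thus $\cE_0(g)$ is finite once $\theta$ is lowered sufficiently, and lowering $\theta$ preserves \eqref{eq:H}. Then $g$ is the fixed point of a linear contraction, so that $g=0$ and $f=0$.

\smallskip\noindent
It remains to recover the derivatives in $\xi$. For $1\le i\le n$ we have
\[
\cL_\Psi\partial_\xi^i\Xi=\partial_\xi^iF-[\partial_\xi^i,\cL_\Psi]\Xi,
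\]
and the first component of the right-hand side vanishes for $t\le t_0$. In the commutator, at most $i-1$ derivatives fall on $\Xi$. If at most $n-1$ derivatives fall on $\Psi$, we use the first inequality in \eqref{eq:Q} with the $\cD^1$-norm on that factor. Otherwise $i=n\ge2$ and no derivative falls on $\Xi$, and we put the $\cD^1$-norm on $\Xi$. With Leibniz' rule in time, this gives
\[
\big\|[\partial_\xi^i,\cL_\Psi]\Xi\big\|_{\theta'',l',\cH}\le C\|\Xi\|_{\theta'',l',\cD^{i-1}}\qquad(\theta''\le\theta,\ l'\ge0).
\]
We now apply \eqref{eq:linear0} $n+1$ times, each time lowering $l$ by $3$ and the radius by $(\theta-\theta')/(n+1)$. This proves \eqref{eq:linear}. Each differentiation is justified by applying \eqref{eq:linear0} and uniqueness to difference quotients in $\xi$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:scalar}]
We write $A=A_i$. All constants in this proof are independent of $K$, $\theta$ and $\gamma$. By \eqref{eq:H}, Lemma~\ref{lem:stationary} applies to $A(t)$ uniformly in $t$, and
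\begin{equation}\label{eq:Mj}
\sum_{j\ge1}(j+1)M_j\le C,\qquad M_j:=\frac1{j!^{3/2}}\sup_t\rho^{j-1}\|\partial_t^jA\|_{\cD\to\cH}.
\end{equation}
Uniqueness and the last assertion follow from Lemma~\ref{lem:stationary}(i) and Gr\"onwall's inequality. We assume at first that $F$ vanishes near $t=0$. Then Lemma~\ref{lem:evolution} gives a smooth solution $\varphi$ that vanishes near $t=0$. We set
\[
R_N=\omega_NP\partial_t^N\varphi,\qquad r_N=\|\Lambda_N^{-1/2}R_N\|_{L^2\cH},\qquad E_N=E_N(\varphi),
\]
and all these quantities are finite. The argument has four steps:
\begin{enumerate}[(i)]
\item an energy estimate, which closes except where the radius grows;
\item a subelliptic estimate in that region, based on Lemma~\ref{lem:subelliptic} below;
\item a bound for the commutators contained in $R_N$;
\item the summation in $N$ and the passage to general $F$.
\end{enumerate}

\smallskip\noindent
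\emph{Step (i).} We have
\[
\frac12\frac d{dt}\|\varphi_N\|^2-\frac{\omega_N'}{\omega_N}\|\varphi_N\|^2+\langle A\varphi_N,\varphi_N\rangle=\langle R_N,\varphi_N\rangle,\qquad
-\frac{\omega_N'}{\omega_N}=\frac{l-2N}t+K(N+1)+\gamma\mathbf 1_{t>t_0}.
\]
The last expression is at least $\Lambda_N/2$ if $t\ge8/K$ or $N=0$, and it is always at least $-2\Lambda_N$. We use Lemma~\ref{lem:stationary}(i), and we take $K$ large to absorb the term $C\|\varphi_N\|^2$. This gives
\begin{equation}\label{eq:step1}
E_0\le Cr_0,\qquad E_N\le Cr_N+C\big\|\Lambda_N^{1/2}\varphi_N\big\|_{L^2(0,8/K;\cH)}\quad(N\ge1).
\end{equation}

\smallskip\noindent
\emph{Step (ii).} We require $16/K\le t_0$. Let $N\ge1$, let $\tau=2^{-j}\cdot4/K$ with $j\ge0$, and put $I_\tau=(\tau/2,4\tau)$ and $\mu=N/\tau\ge1$. On $I_\tau$, both $\Lambda_N$ and $\Lambda_{N-1}$ are comparable to $\mu$, and
\begin{equation}\label{eq:ratio}
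\omega_N=\rho N^{-3/2}\omega_{N-1}\le C\theta\mu^{-3/2}\omega_{N-1}.
\end{equation}
Fix $\eta\in C_c^\infty(1/2,4)$ with $\eta=1$ on $[1,2]$. The function $\psi=\eta(t/\tau)\,\omega_N$ satisfies $|\psi'|\le C\mu\,\omega_N$ and $|\psi''|\le C\mu^2\omega_N$. We set $\phi=\partial_t^{N-1}\varphi$ and $g=\psi\phi$, so that
\[
g_t=\psi\phi_t+\psi'\phi,\qquad Pg=\psi P\phi+\psi'\phi,\qquad Pg_t=\psi P\phi_t+\psi'\phi_t+\psi'P\phi+\psi''\phi .
\]
In this step all norms are taken in $L^2(I_\tau)$ with respect to time. For $N'\in\{N-1,N\}$ let
\[
e_{N'}=\mu^{1/2}\|\varphi_{N'}\|+\|\partial_\zeta\varphi_{N'}\|+\mu^{-1/2}\|R_{N'}\| .
\]
By \eqref{eq:ratio},
\begin{gather*}
\|g\|_\cV\le C\theta\mu^{-3/2}e_{N-1},\qquad \|Pg\|+\|\psi'\phi\|\le C\theta\mu^{-1}e_{N-1},\\
\|g_t\|_\cV+\mu^{-1/2}\|Pg_t\|\le C(e_N+\theta e_{N-1}).
\end{gather*}
We apply Lemma~\ref{lem:subelliptic} to $g$ with $\ell^2=\ee/\mu$, where $\ee\in(0,1)$. Since $\varphi_N=g_t-\psi'\phi$ on $[\tau,2\tau]$, we find
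\[
\mu^{1/2}\|\varphi_N\|_{L^2(\tau,2\tau;\cH)}\le C\ee^{1/2}e_N+C\theta\ee^{-1}e_{N-1}.
\]
The intervals $[\tau,2\tau]$ cover $(0,8/K]$, and the intervals $I_\tau$ have bounded overlap. We square, sum over $\tau$, insert the result in \eqref{eq:step1} and fix $\ee$ small. This yields
\begin{equation}\label{eq:step2}
E_N\le Cr_N+C\theta\,(E_{N-1}+r_{N-1})\qquad(N\ge1).
\end{equation}

\smallskip\noindent
\emph{Step (iii).} Leibniz' rule gives, at each time,
\[
\|R_N\|\le\|F_N\|+\sum_{j=1}^N\binom Nj^{-1/2}M_j\,\rho\,\|\varphi_{N-j}\|_\cD .
\]
We have $A\varphi_N=R_N-\rho^{-1}(N+1)^{3/2}\varphi_{N+1}$. Hence Lemma~\ref{lem:stationary}(ii) trades the $\cD$-norm for one time derivative:
\begin{equation}\label{eq:trade}
\rho\|\varphi_N\|_\cD\le C\rho\big(\|R_N\|+\|\varphi_N\|\big)+C(N+1)^{3/2}\|\varphi_{N+1}\| .
\end{equation}
For $1\le j\le N$ we have $\binom Nj\ge N-j+1$, and therefore
\[
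\|R_N\|\le\|F_N\|+C\sum_{j=1}^NM_j\Big(\rho\|R_{N-j}\|+\|\varphi_{N-j}\|+(N-j+1)\|\varphi_{N-j+1}\|\Big).
\]
Recall that $\Lambda_N$ increases with $N$, that $\Lambda_N\ge K(N+1)$, and that $\rho\le C\theta$. It follows that
\begin{equation}\label{eq:step3}
r_N\le\|\Lambda_N^{-1/2}F_N\|_{L^2\cH}+C\sum_{j=1}^NM_j\Big(\theta\,r_{N-j}+K^{-1}(E_{N-j}+E_{N-j+1})\Big).
\end{equation}

\smallskip\noindent
\emph{Step (iv).} No index larger than $N$ appears in \eqref{eq:step2} or \eqref{eq:step3}. We multiply these inequalities by $(N+1)^q$ and sum over $N\le N_1$, using $(N+1)^q\le(j+1)(N-j+1)^q$ and \eqref{eq:Mj}. The finite sums $\mathsf E=\sum(N+1)^qE_N$ and $\mathsf r=\sum(N+1)^qr_N$ satisfy
\[
\mathsf E\le C\mathsf r+C\theta\,\mathsf E,\qquad \mathsf r\le\cR_q(F)+C\theta\,\mathsf r+CK^{-1}\mathsf E .
\]
For $\theta$ small and $K$ large we get $\mathsf E+\mathsf r\le C\cR_q(F)$, and we let $N_1\to\infty$. By \eqref{eq:trade},
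\[
\|\rho\Lambda_N^{-1/2}\varphi_N\|_{L^2\cD}\le C\big(r_N+E_N+(N+1)^{1/2}E_{N+1}\big),
\]
which completes the proof of \eqref{eq:scalar} when $F$ vanishes near $t=0$.

\smallskip\noindent
For general $F$, let $\chi$ be of Gevrey class $3/2$, with $\chi=0$ for $t\le1$ and $\chi=1$ for $t\ge2$. Let $F^\delta=\chi(t/\delta)F$. Since $\rho\le4\theta\delta^2$ for $t\le2\delta$, the sum $\sum_j(j+1)j!^{-3/2}\sup_t\rho^j|\partial_t^j(\chi(t/\delta))|$ stays bounded as $\delta\to0$. Hence
\[
\cR_q(F-F^\delta)\le C\sum_N(N+1)^q\|\Lambda_N^{-1/2}F_N\|_{L^2(0,2\delta;\cH)}\longrightarrow0 .
\]
By \eqref{eq:scalar}, the corresponding solutions converge, and their limit is the required solution.
\end{proof}

\noindent
It remains to prove the inequality used in Step (ii). This is the point at which the monotonicity of the datum produces a gain.

\begin{lemma}\label{lem:subelliptic}
Assume \eqref{eq:H}, and let $P=\partial_t+A_i$. For all $g\in C_c^\infty((0,t_0);\cD_i)$ and $0<\ell\le1$,
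\[
\|g_t\|\le C\Big(\ell\|g_t\|_\cV+\ell^{-2}\|g\|_\cV+\ell^{-1}\|Pg\|+\ell^2\|Pg_t\|\Big),
\]
where all norms are taken in $L^2$ with respect to time.
\end{lemma}

\begin{proof}
Let $\mathsf S$ be the sum in brackets. For $t\le t_0$ we have $w=e^{-\zeta}m=he^{-\zeta}$, so that $w_\zeta=-w$. The lower-order part of $A_i$ is bounded from $\cV$ to $\cH$. Removing it changes $\mathsf S$ by at most a constant factor, so we may assume that
\[
P=\cT-a\partial_\zeta^2,\qquad\cT=\partial_t-w\partial_\xi .
\]
We set $\mathsf X=\|g_t\|$ and $\mathsf Y=\|g_{\zeta\zeta}\|+\|Pg\|$. Then $\|\cT g\|\le C\mathsf Y$ and $\|wg_\xi\|\le\mathsf X+C\mathsf Y$. The integrals below are taken in $(t,\xi,\zeta)$. The two integral identities that we use are continuous for the $\cD$-norm, so it suffices to check them for trigonometric polynomials in $\xi$.

\smallskip\noindent
For either boundary condition, integration by parts gives
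\[
\int\cT g\;g_{\zeta\zeta}=-\int wg_\xi\,g_\zeta-\frac12\int w_\xi\,g_\zeta^2 .
\]
Since $\cT g=ag_{\zeta\zeta}+Pg$, it follows that
\begin{equation}\label{eq:Y}
\mathsf Y^2\le C\big(\mathsf X\|g_\zeta\|+\|g_\zeta\|^2+\|Pg\|^2\big)\le C\ell^2\,\mathsf S(\mathsf X+\mathsf S).
\end{equation}
Next, $[\partial_\zeta,\cT]=w\partial_\xi$, and hence $g_t=\cT g+\partial_\zeta\cT g-\cT g_\zeta$. We test this identity with $\chi g_t$, where $\chi=\min(\zeta/\ell,1)$:
\[
\int\chi g_t^2=\int\cT g\,\big(\chi g_t-\partial_\zeta(\chi g_t)\big)+\int\chi g_\zeta\big(\cT g_t-w_\xi g_t\big).
\]
The first integral on the right is at most $C\ell^{-1}\mathsf Y(\mathsf X+\mathsf S)$. In the second we write $\cT g_t=a\partial_\zeta^2g_t+Pg_t$ and integrate by parts once. There is no boundary term, because $\chi(0)=0$. The second integral is thus at most
\[
C\big(\mathsf Y+\ell^{-1}\|g_\zeta\|\big)\|g_{t\zeta}\|+C\|g_\zeta\|\big(\|Pg_t\|+\mathsf X\big)\le C(\ell^{-1}\mathsf Y+\mathsf S)(\mathsf X+\mathsf S).
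\]
Poincar\'e's inequality on $(0,2\ell)$ gives $\mathsf X^2\le C\int\chi g_t^2+C\ell^2\|g_{t\zeta}\|^2$. Together with \eqref{eq:Y}, we arrive at
\[
\mathsf X^2\le C\,\mathsf S^{1/2}(\mathsf X+\mathsf S)^{3/2},
\]
and therefore $\mathsf X\le C\mathsf S$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof-main}

\noindent
We take $n=k+2$, so that $L=3\varkappa=9k+27$ and $s=2L+n+6$. We fix $M\ge1$ with $\bar m,\bar Q\ge2/M$, and we let $K=K_0$ and $\theta_0$ be given by Proposition~\ref{prop:linear}. Then \eqref{eq:H} holds whenever $|\Psi|_\theta$ is small and the first component of $\Psi$ vanishes for $t\le t_0$.

\subsection{The approximate solution}$\,$

\noindent
At $t=0$ we have $(\xi,z)=(x,y)$ and $W_0=e^y(U-u_0)$. For small $\delta$, the Crocco variable $\zeta_0=z-\log(W_0/h)$ has a derivative in $z$ that is bounded away from zero. Let $Z_0$ be its inverse, and set
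\[
Q_0=(\partial_z\zeta_0)^2\circ Z_0,\qquad g_0=(Q_0-\bar Q_{|t=0})/\varpi .
\]
For two data, the mean value theorem writes $Z_0-Z_0'$ as the product of $(\zeta_0-\zeta_0')\circ Z_0'$ and a function with $s-4$ bounded derivatives. In the same way, $Q_0-Q_0'$ is a combination, with such coefficients, of $Z_0-Z_0'$ and $\partial_z(\zeta_0-\zeta_0')\circ Z_0'$. As $Z_0'-\zeta$ is bounded, we obtain
\[
\|g_0-g_0'\|_{H^{s-4}}\le C\|u_0-u_0'\|_s .
\]
We define $g_1,\dots,g_L$ recursively by the requirement that
\[
\Psi^0=\Big(0,\ \sum_{j=0}^Lg_j\frac{t^j}{j!}\Big)\qquad\text{satisfies}\qquad\cN_2(\Psi^0)=O(t^L).
\]
Each step costs two derivatives. Thus every $g_j$ lies in $H^{n+2}$, depends in a Lipschitz way on $u_0$, and vanishes when $u_0=\bar u_0$.

\smallskip\noindent
The $g_j$ satisfy the Neumann condition. Indeed, by compatibility, the Taylor series in $t$ generated by $u_0$ solves \eqref{eq:w} modulo $t^{L+1}$ and satisfies $w_{|z=0}=h$ modulo $t^{L+2}$. The computations in Lemma~\ref{lem:equivalence} and \eqref{eq:Crocco} apply to such series, with $\zeta=-\log(w/h)$. The resulting series for $Q$ satisfies $\cF_2(h,Q)=0$ and \eqref{eq:bc} modulo $t^{L+1}$. The Taylor coefficients of $(Q-\bar Q)/\varpi$ are therefore the $g_j$, and $\partial_\zeta g_j=0$ at $\zeta=0$.

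\smallskip\noindent
By \eqref{eq:Crocco}, $\cN_1(\Psi^0)=0$ for $t\le t_0$. Hence $\cN(\Psi^0)$ vanishes to order $L$ at $t=0$. It is also of Gevrey class $3/2$ on $[0,T]$ with values in $\cH^n$, with a radius that depends only on $\bar u$. After lowering $\theta_0$ if necessary, we obtain
\begin{equation}\label{eq:approx}
|\Psi^0-\Psi'^0|_{\theta_0}+\|\cN(\Psi^0)-\cN(\Psi'^0)\|_{\theta_0,L,\cH^n}\le C\|u_0-u_0'\|_s .
\end{equation}
In particular, $|\Psi^0|_{\theta_0}$ and $\|\cN(\Psi^0)\|_{\theta_0,L,\cH^n}$ are at most $C\delta$.

\subsection{Existence and Lipschitz dependence}$\,$

\noindent
Let $\theta_i=\theta_0(1+2^{-i})/2$. We define $\Psi^{i+1}=\Psi^i+\Xi^i$ by solving
\[
\cL_{\Psi^i}\Xi^i=-\cN(\Psi^i),\qquad\text{so that}\qquad\cN(\Psi^{i+1})=\cQ(\Xi^i,\Xi^i).
\]
By induction, the first components of $\Psi^i$, $\Xi^i$ and $\cN(\Psi^i)$ vanish for $t\le t_0$. Let $\ee_i=\|\cN(\Psi^i)\|_{\theta_i,3\varkappa,\cH^n}$. As long as $|\Psi^i|_{\theta_i}$ is small, \eqref{eq:linear}, \eqref{eq:Sobolev} and \eqref{eq:product} give, with one constant $C_1\ge1$,
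\[
\|\Xi^i\|_{\theta_{i+1},2\varkappa,\cD^n}+[\Xi^i]_{\theta_{i+1},\varkappa,\cD^n}+|\Xi^i|_{\theta_{i+1}}\le C_1^{i+1}\ee_i,\qquad \ee_{i+1}\le C_1^{i+1}\ee_i^2 .
\]
Note that the quadratic term restores the powers of $t$ that were lost in \eqref{eq:linear}. If $2C_1^2\ee_0\le1$, then $\ee_i\le(2C_1)^{-i}\ee_0$, and the norms of $\Xi^i$ above are at most $C_12^{-i}\ee_0$. For small $\delta$ the iteration therefore continues indefinitely. It converges to a solution $\Psi$ of \eqref{eq:N} with
\begin{equation}\label{eq:solution}
\|\Psi-\Psi^0\|_{\theta_0/2,2\varkappa,\cD^n}+|\Psi|_{\theta_0/2}\le C\delta ,
\end{equation}
and $\Psi=0$ if $u_0=\bar u_0$.

\smallskip\noindent
For two data, let $\Xi=(\Psi-\Psi^0)-(\Psi'-\Psi'^0)$. Since $\cN$ is quadratic,
\[
\cL_{(\Psi+\Psi')/2}\,\Xi=\cN(\Psi'^0)-\cN(\Psi^0)-\cQ\big(\Psi^0-\Psi'^0,\ \Psi-\Psi^0+\Psi'-\Psi'^0\big).
\]
By \eqref{eq:product}, \eqref{eq:approx} and \eqref{eq:solution}, the norm $\|\cdot\|_{\theta_0/2,2\varkappa,\cH^n}$ of the right-hand side is at most $C\|u_0-u_0'\|_s$. Proposition~\ref{prop:linear} and \eqref{eq:Sobolev} then bound $[\Xi]_{\theta_0/4,\varkappa-2,\cD^n}$ by the same quantity. As $\varkappa-2>2n$, we conclude that $\Psi(0)=(0,g_0)$ and
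\begin{equation}\label{eq:Lip}
\|\Psi-\Psi'\|_{C^n([0,T];\cD^n)}\le C\|u_0-u_0'\|_s .
\end{equation}

\subsection{Return to the physical variables}$\,$

\noindent
By \eqref{eq:Lip} and the Sobolev inequalities, the derivatives $\partial_t^N\partial_\xi^j\partial_\zeta^i\Psi$ with $N\le n$, $j\le n-1$ and $i\le1$ are bounded and continuous. Equation \eqref{eq:N} expresses $\Psi_{\zeta\zeta}$ as a smooth function of $\Psi$ and its first derivatives. By induction on the number of $\zeta$-derivatives, $\Psi\in C_b^{n-1}=C^{k+1}_b$. Next,
\[
Z-\bar Z=\int_0^\zeta\big((\bar Q+\varpi g)^{-1/2}-\bar Q^{-1/2}\big)\,d\zeta' .
\]
We have $\varpi\in L^2(\R_+)$, and the $(t,\xi)$-derivatives of $g$ up to order $n-1$ are bounded in $L^2_\zeta$. Hence $Z-\zeta\in C^{k+1}_b$. Both $\Psi$ and $Z-\zeta$ depend on $u_0$ in a Lipschitz way in this norm.

\smallskip\noindent
Lemma~\ref{lem:equivalence} now gives a classical solution of \eqref{eq:Prandtl} with datum $u_0$. Its profile is determined by
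\[
W(t,\xi,Z)=e^{Z-\zeta}m .
\]
Inverting $Z$ costs one derivative in the Lipschitz estimate. This proves (i) and (ii), and the solution is admissible by \eqref{eq:solution} and \eqref{eq:Lip}.

\subsection{Uniqueness}$\,$

\noindent
Consider two admissible solutions with the same datum, given by $\Psi$ and $\Psi'$. At $t=0$ the condition $m=h$ forces $\zeta=\zeta_0$, so that $\Psi(0)=\Psi'(0)$. The difference $\Xi=\Psi-\Psi'$ solves $\cL_{\Psi_*}\Xi=0$, with $\Psi_*=(\Psi+\Psi')/2$. Its first component vanishes on $[0,t_0]$, and by Lemma~\ref{lem:stationary}(i) so does the second.

\smallskip\noindent
The equation therefore remains true if we multiply $\Psi_*$ by a Gevrey-$3/2$ function with values in $[0,1]$, which vanishes near $t=0$ and equals $1$ for $t\ge t_0$. The new state satisfies \eqref{eq:H} with $n=2$, for some $M$, all $K\ge1$ and all small $\theta$. Proposition~\ref{prop:linear} gives $\Xi=0$. This proves (iii) and completes the proof of Theorem~\ref{thm:main}.\qed

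\section{Proof of Corollary~\ref{cor:reversal}: analytic solutions and reversal}\label{sec:proof-cor}

\noindent
We first show that solutions which are analytic in the tangential variable are regular. Their local existence is essentially known \cite{LCS,KV}. We include the argument because we need analyticity in all variables, uniformly in $z$. It combines a weighted norm of Asano's type \cite{Asano} with Angenent's parameter trick \cite{Angenent}.

\begin{prop}\label{prop:analytic}
Let $t_1$ lie in a compact subset of $I$. Let $W_1$ and $\partial_zW_1$ be bounded and continuous on $\{|\Im\xi|<2r\}\times[0,\infty)$, holomorphic in $\xi$ and real for real $\xi$, with $W_1(\xi,0)=h(t_1,\xi)$. There is $T_1>0$, depending only on $U$, $r$, the compact set and these bounds, such that \eqref{eq:W} has a unique solution on $[t_1,t_1+T_1]$ with $W(t_1)=W_1$ and $W_{|z=0}=h$ for which $W$ and $W_z$ are bounded and holomorphic in a strip. On every compact subinterval of $(t_1,t_1+T_1)$ it satisfies $|\partial^\alpha W|\le C^{|\alpha|+1}\alpha!$.
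\end{prop}

\begin{proof}
For $Y=W-h$ we write \eqref{eq:W} as $Y_t-\nu Y_{zz}=\mathcal K(Y)$. We set $t=t_1+\lambda\tau$ and treat $\lambda$ as a complex parameter with $|\lambda-1|<r$. After reducing $r$, all coefficients are holomorphic for $\tau\le r$ and $|\Im\xi|<2r$, and $\lambda\nu$ stays in a compact subset of the right half-plane.

\smallskip\noindent
Let $S(\tau,\tau')$ be the Dirichlet heat semigroup on $\R_+$ at the complex time $\int_{\tau'}^\tau\lambda\nu$. By the explicit kernel, $S$ is bounded on $L^\infty$ and on bounded Lipschitz functions that vanish at $0$. Moreover, $\partial_zS$ has norm at most $C(\tau-\tau')^{-1/2}$ on $L^\infty$. We solve
\begin{equation}\label{eq:Duhamel}
Y(\tau)=S(\tau,0)Y_1+\lambda\int_0^\tau S(\tau,\tau')\,\mathcal K(Y)(\tau')\,d\tau'
\end{equation}
among the functions that are holomorphic in $(\lambda,\xi)$ on the set $d:=r-|\Im\xi|-R\tau>0$, where $R\ge1$. We use the norm
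\[
\sup\big(|Y|+|Y_z|+d^{1/4}|Y_\xi|\big).
\]
The derivative $Y_\xi$ enters $\mathcal K$ linearly, also through $V=\int_0^ze^{-z'}W_\xi\,dz'$. On any ball, the map $Y\mapsto d^{1/4}\mathcal K(Y)$ is therefore bounded and Lipschitz with values in $L^\infty$. By Cauchy's estimate, the $\xi$-derivative of the integrand in \eqref{eq:Duhamel} is $O(d(\tau')^{-5/4})$. Since $d(\tau')=d(\tau)+R(\tau-\tau')$,
\[
\int_0^\tau d(\tau')^{-5/4}d\tau'\le\frac4R\,d(\tau)^{-1/4},\qquad
\int_0^\tau(\tau-\tau')^{-1/2}d(\tau')^{-1/4}d\tau'\le4\Big(\frac\tau R\Big)^{1/4}.
\]
So \eqref{eq:Duhamel} is a contraction for large $R$, and we take $T_1=r/(4R)$. Any solution in the stated class satisfies \eqref{eq:Duhamel} and has finite norm for some smaller $r$. The same estimate thus gives uniqueness, step by step in time.

\smallskip\noindent
By uniqueness, $Y(\lambda,\tau)=Y(1,\lambda\tau)$ for real $\lambda$. Hence $W$ and $W_z$ extend to bounded holomorphic functions of $(t,\xi)$ near each point with $t_1<t<t_1+T_1$, uniformly in $z$. Finally, we solve \eqref{eq:W} for $W_{zz}$. The vector $(W,W_z,V)$ then satisfies a first-order system of Cauchy--Kovalevskaya type, with $z$ as the evolution variable. We apply the abstract Cauchy--Kovalevskaya theorem \cite{Nirenberg,Nishida} at each $z_0\ge0$. It provides a bounded solution that is holomorphic in $z$ on a disc of uniform radius, and it gives uniqueness among solutions that are $C^1$ in real $z$ and holomorphic in $(t,\xi)$. Thus $W$ is uniformly analytic in $z$ as well.
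\end{proof}

\noindent
In particular, suppose that $W$ and $W_z$ are bounded and holomorphic in a fixed strip on some open time interval. Applying the proposition at each time, we see that the solution is regular on every compact subinterval.

\begin{proof}[Proof of Corollary~\ref{cor:reversal}]
For small $\ee,\sigma>0$ we start at the time $t_1=-\sigma$ from
\[
u=U\varphi_\ee(z),\qquad\varphi_\ee(z)=\ee(1-e^{-z})+(1-\ee)(1-e^{-z})^3 .
\]
The profile is $W_1=h\big(\ee+(1-\ee)(3-3e^{-z}+e^{-2z})\big)$, and $W_1-\partial_zW_1=he^z\varphi_\ee'\ge\ee h$. Proposition~\ref{prop:analytic} gives a solution $\bar u$ whose lifespan $T_1$ and bounds do not depend on $\ee$ and $\sigma$. By \eqref{eq:Duhamel}, $\bar W(0)-W_1$ and its $z$-derivative are $O(\sigma^{1/4})$. Hence \eqref{eq:monotone} holds at $t=0$ if $\sigma$ is small in terms of $\ee$.

\smallskip\noindent
The derivatives $\partial_x\bar u$ and $\partial_y\bar u$ are bounded, so that $|\bar u|+|\bar v|\le Cy$. Let $\tau=t+\sigma$. At $x=x_0$, for some $c_0>0$ and all small $\tau$, we have
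\[
\partial_t\bar u-\partial_y^2\bar u\le-c_0+Cy,\qquad\bar u_{|\tau=0}\le C(\ee y+y^3).
\]
The comparison principle for the heat equation gives
\[
\bar u\le C(\ee y+y^3+7\tau y)-c_0\int_0^\tau\operatorname{erf}\Big(\frac y{2\sqrt{\tau'}}\Big)d\tau',
\qquad\text{hence}\qquad
\partial_y\bar u_{|y=0}\le C(\ee+7\tau)-2c_0\sqrt{\tau/\pi}.
\]
We choose first $\tau_*<T_1$ and then $\ee$ so that the last expression is negative at $\tau=\tau_*$. We then choose $\sigma<\tau_*$ so that \eqref{eq:monotone} holds, and we set $T=\tau_*-\sigma$. The solution $\bar u$ is regular on $[0,T]$ and satisfies $\partial_y\bar u(T,x_0,0)<0$. For small $\delta$, Theorem~\ref{thm:main} transfers this inequality to all nearby solutions, and their data are still strictly increasing.
\end{proof}

\section{An explicit example}\label{sec:example}

\noindent
We conclude with a shear flow to which the formulas of \cite{DK1} apply. Let
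\[
U(t)=4e^t-e^{4t},\qquad\bar u(t,y)=U(t)-4e^{t-y}+e^{4t-2y},\qquad\bar v=0,\qquad \tfrac13\ln2<T<\tfrac13\ln4 .
\]
Then $U>0$ on $[0,T]$, and $\bar u$ solves \eqref{eq:Prandtl}. Its profile $\bar W=4e^t-e^{4t-z}$ belongs to $\cG$, and $e^y\partial_y\bar u_0=4-2e^{-y}\ge2$. The wall shear changes sign at $t=\frac13\ln2$. After that time $\bar u$ has a non-degenerate minimum at
\[
y_*(t)=3t-\ln2,\qquad\text{with}\qquad\partial_y^2\bar u(t,y_*(t))=8e^{-2t}.
\]
For the osculating parabola, the unstable mode of \cite{DK1} grows at the rate $\sqrt{2|k|}\,e^{-t}$ in the frequency $k$. The frozen-coefficient analysis thus predicts an amplification of order $e^{c\sqrt{|k|}}$ between $t=\frac13\ln2$ and $t=T$, which no Sobolev norm can control. By Theorem~\ref{thm:main}, the nonlinear solution map from $t=0$ to $t=T$ is nevertheless defined and Lipschitz on a Sobolev neighbourhood of $\bar u_0$ in the set of compatible data.

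\appendix
\section{The stationary operator}

\noindent
We collect the properties of the operator $A$ in \eqref{eq:A} that were used above.

\begin{lemma}\label{lem:stationary}
Let $m,a\ge1/C_0$ and $\|(m,m_\xi,a,a_\zeta,a_1)\|_{L^\infty}+\|a_0\|_*\le C_0$, and let $i\in\{1,2\}$. There exist $c,C,\lambda_0>0$, depending only on $C_0$, such that for all $\varphi\in\cD_i$:
\begin{enumerate}[(i)]
\item $\langle A\varphi,\varphi\rangle\ge c\|\varphi_\zeta\|^2-C\|\varphi\|^2$;
\item $\|\varphi\|_\cD\le C(\|A\varphi\|+\|\varphi\|)$;
\item $A+\lambda:\cD_i\to\cH$ is an isomorphism for $\lambda\ge\lambda_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Trigonometric polynomials in $\xi$ are dense in $\cD_i$, which justifies the integrations by parts. Part (i) follows by integrating by parts and using \eqref{eq:multiplier}. It implies $\|\varphi\|_\cV\le C(\|A\varphi\|+\|\varphi\|)$. Therefore the function
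\[
F=e^{-\zeta}\varphi_\xi+\frac am\varphi_{\zeta\zeta}
\]
satisfies the same bound in $\cH$. For both boundary conditions we have $\langle e^{-\zeta}\varphi_\xi,\varphi_{\zeta\zeta}\rangle=\langle e^{-\zeta}\varphi_\xi,\varphi_\zeta\rangle$. Testing with $\varphi_{\zeta\zeta}$, we obtain
\[
c\|\varphi_{\zeta\zeta}\|^2\le\|F\|\,\|\varphi_{\zeta\zeta}\|+\big(\|F\|+C\|\varphi_{\zeta\zeta}\|\big)\|\varphi_\zeta\| .
\]
This bounds $\varphi_{\zeta\zeta}$, and then $e^{-\zeta}\varphi_\xi$, which proves (ii).

\smallskip\noindent
By (i) and (ii), $\|\varphi\|_\cD\le C_\lambda\|(A+\lambda)\varphi\|$ for large $\lambda$. This holds uniformly along the segment that joins $A$ to $A_0=-e^{-\zeta}\partial_\xi-\partial_\zeta^2$. The range of $A_0+\lambda$ is closed. It contains all trigonometric polynomials in $\xi$, by the Lax--Milgram theorem applied to each Fourier mode. The method of continuity gives (iii).
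\end{proof}

\begin{lemma}\label{lem:evolution}
Let $A\in C^\infty((0,T];\mathcal L(\cD_i,\cH))$ satisfy the assumptions of Lemma~\ref{lem:stationary} uniformly in time, and let $F\in C^\infty((0,T];\cH)$ vanish near $t=0$. Then $\varphi_t+A\varphi=F$ has a solution $\varphi\in C^\infty((0,T];\cD_i)$ that vanishes near $t=0$.
\end{lemma}

\begin{proof}
After multiplication by $e^{-\lambda t}$, we may assume that each $A(t)$ is invertible and that $-A(t)$ generates a contraction semigroup. We use Kato's theorem \cite[Ch.~5, Thm.~5.3]{Pazy}: for a stable family of generators which has a fixed domain and is strongly $C^1$ on it, a $C^1$ source and a datum in the domain give a unique solution in $C^1(\cH)\cap C(\cD_i)$. We apply it, with zero datum at a small positive time, to
\[
\psi_t+(A-A_tA^{-1})\psi=F_t-A_tA^{-1}F .
\]
Then $\varphi=A^{-1}(F-\psi)$ satisfies $\varphi_t=\psi$, and so $\varphi_t+A\varphi=F$. The operator in the equation for $\psi$ differs from $A$ by a smooth family of bounded operators. The argument can therefore be repeated indefinitely.
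\end{proof}

\end{document}
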